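\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\parag}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\akappa}{\widetilde{\kappa}}
\newcommand{\aN}{\widetilde{N}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\begin{center}
\Large\textbf{An exponential lower bound on\\[1ex] approximate stabilizer rank}
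\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The \emph{approximate stabilizer rank} of a quantum state is the least number of stabilizer states whose span comes close to it. For tensor powers of a magic state, this number governs the cost of the stabilizer-decomposition method for sampling from quantum circuits. Proving that it grows superpolynomially has been an open problem since 2016. The best known lower bound is nearly quadratic, and the recent exponential bound of Liu and Zhou is for exact decompositions.

We prove an exponential lower bound. For every pure state $\psi$ that is not a stabilizer state there is a constant $c>0$ such that every linear combination of $r$ stabilizer states has fidelity at most $r2^{-cn}$ with $\psi^{\otimes n}$. No assumption is made on the coefficients.

The main step is a \emph{precision amplification theorem}, proved with a family of sub-additive and sub-multiplicative functionals that weigh rank against norm. It says that weak approximations of subexponential rank to powers of the $T$ state would give exponentially precise approximations of subexponential rank to powers of every state. We rule these out using the planar spectral prices for tensors recently constructed by OpenAI, which we take as a cited input.
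\end{abstract}

{\small\noindent\textbf{Keywords.} stabilizer rank, magic states, classical simulation, asymptotic spectrum of tensors, quadratic phases\\[1ex]
\textbf{MSC.} 81P68, 68Q17, 15A69}

\section{Introduction}

\subsection{The approximate stabilizer rank problem}

A \emph{state} on $q$ qubits is a unit vector in $(\CC^2)^{\otimes q}$. It is a \emph{stabilizer state} if, up to a phase, it is the image of $\ket{0^q}$ under a Clifford unitary. The \emph{stabilizer rank} $\chi(v)$ of a vector $v$ is the least number of stabilizer states whose span contains $v$. The \emph{$\delta$-approximate stabilizer rank} of a state $\psi$ is
\[
\chi_\delta(\psi)=\min\{\chi(u) : \norm{\psi-u}\le\delta\}.
\]
The central example is the $n$th tensor power of the magic state
\[
T=\tfrac{1}{\sqrt2}\bigl(\ket0+e^{i\pi/4}\ket1\bigr).
\]
Bravyi, Smith and Smolin \cite{BSS16} used exact decompositions of magic states to compute output probabilities of quantum circuits. Bravyi and Gosset \cite{BG16} showed that approximate decompositions suffice for approximate sampling, and that $\chi_\delta(T^{\otimes n})=O(2^{0.23n}\delta^{-2})$. The approximate stabilizer rank problem asks for an unconditional superpolynomial lower bound on $\chi_\delta(T^{\otimes n})$ at a fixed error $\delta>0$; see \cite{BBC19,PSV22,MT24}.

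\parag{Earlier bounds}
Bravyi et al.\ \cite{BBC19} gave an exponential bound for decompositions into a restricted family of product states. For unrestricted decompositions, Peleg, Shpilka and Volk \cite{PSV22} proved $\Omega(\sqrt n/\log n)$ at small constant error. Mehraban and Tahmasbi \cite{MT24} improved this to $\Omega(n^2/\mathrm{polylog}\,n)$, which is the best bound we know of. Kalra and Sinha \cite{KS25} obtained a nearly linear bound that persists at exponentially small fidelity.

Very recently, Liu and Zhou \cite{LZ26} proved that the \emph{exact} rank $\chi(T^{\otimes n})$ is exponential. They split the qubits among three parties and evaluate a spectral point of tensors on the tripartite normal form of a stabilizer state. We use that idea in Section~\ref{sec:price}. A bound on exact rank does not by itself bound approximate rank, since an arbitrarily small perturbation can change the rank.

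\parag{Our main result}
For nonzero vectors $u,v$ let $F(u,v)=|\langle u,v\rangle|^2/(\norm u^2\norm v^2)$ be their \emph{fidelity}.

\begin{theorem}\label{main}
Let $\psi$ be a state that is not a stabilizer state. There is a constant $c=c(\psi)>0$ such that, for all $n\ge1$ and all nonzero vectors $\varphi$,
\[
F(\varphi,\psi^{\otimes n})\le 2^{-cn}\,\chi(\varphi).
\]
In particular, $\chi_\delta(\psi^{\otimes n})\ge(1-\delta^2)\,2^{cn}$ for all $0\le\delta<1$.
\end{theorem}

The second statement follows from the first. The squared distance from $v$ to the line through $u$ is $(1-F(u,v))\norm v^2$, and therefore
\begin{equation}\label{distfid}
\norm{u-v}\le\delta\norm v,\quad \delta<1\qquad\Longrightarrow\qquad F(u,v)\ge1-\delta^2 .
\end{equation}
For $\psi=T$ and fixed $\delta\in(0,1)$, the theorem and \cite{BG16} give $\chi_\delta(T^{\otimes n})=2^{\Theta(n)}$. Our proof does not give a numerical value for $c$.

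\parag{Quadratic phases}
If $Q$ is a polynomial of degree at most two over $\FF_2$, then $\sum_x(-1)^{Q(x)}\ket x$ is a multiple of a stabilizer state. The vector $\sum(-1)^{xyz}\ket{xyz}$ on three qubits is not. Theorem~\ref{main} thus has the following consequence in higher-order Fourier analysis.

\begin{corollary}
There is a constant $c>0$ with the following property. Let $P=\sum_{i=1}^n x_iy_iz_i$, and let $g:\FF_2^{3n}\to\CC$ be any linear combination of $r$ functions $(-1)^Q$ with $\deg Q\le2$. Then
$\bigl|\EE\,[(-1)^Pg]\bigr|^2\le r\,2^{-cn}\,\EE\,|g|^2$.
\end{corollary}

Small correlation with each individual quadratic phase does not suffice for this, because the coefficients of $g$ may be much larger than its norm.

\subsection{Spectral prices for tensors}

A \emph{spectral point}, in the sense of Strassen \cite{Str88}, is a normalised nonnegative function on tensors that is additive under direct sum, multiplicative under tensor product and monotone under local linear maps. We need a recent theorem on compatible families of spectral points for tensors whose legs are placed in the plane. All logarithms are to base two.

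Let $S$ be a finite set of at least two points in the Euclidean plane, called \emph{sites}. A \emph{tensor on $S$} has one leg for each site. Legs may have dimension one, and tensor products are taken site by site. A real or complex \emph{restriction} of a tensor is its image under a tensor product of real or complex linear maps, one for each site.

For a nonempty subset $I\subseteq S$, let $\Delta(I)$ be half the perimeter of the convex hull of $I$. For two points this is their distance. The \emph{label} $D_I(d)$ is the tensor $\sum_{j=1}^d\bigotimes_{s\in I}e_j$, with one-dimensional legs outside $I$. A product of labels has \emph{weight}
\[
w\Bigl(\bigotimes\nolimits_\nu D_{I_\nu}(d_\nu)\Bigr)=\sum\nolimits_\nu\Delta(I_\nu)\log d_\nu .
\]

\begin{theorem}[OpenAI]\label{prices}
There is a nonempty family $\mathcal H$ of functions, called prices, on nonzero real tensors placed in the plane, with the following properties for tensors on any $S$.
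\begin{enumerate}[label=\upshape(\alph*)]
\item $H(X')\le H(X)$ if $H\in\mathcal H$ and $X'$ is a real restriction of $X$.
\item $H(Y)=w(Y)$ if $H\in\mathcal H$ and $Y$ is a product of labels.
\item $H(X_1+\dots+X_m)\le\max_a H(X_a)+\Delta(S)\log m$ if $H\in\mathcal H$.
\item If $Y$ is a product of labels and $X$ is a real tensor of the same format with $F(X,Y)>0$, then
\[
w(Y)\le\sup_{H\in\mathcal H}H(X)+\Delta(S)\log\frac1{F(X,Y)}.
\]
\end{enumerate}
\end{theorem}

Here $\mathcal H$ is the family of compatible Euclidean spectral prices over the reals. On $S$, each of them is $\Delta(S)$ times the logarithm of a spectral point. Statements (a)--(c) come from \cite[Theorems 1.1 and 5.3]{OAI26a}, and statement (d) is the correlation theorem \cite[Theorems 5.8 and 8.3]{OAI26b}. We quote them in the form, and with the numbering, given in the opening guide of Feng's survey \cite{Fen26}. These sources are recent preprints, and we do not reprove their results. We use them once, in Section~\ref{sec:price}, through the following immediate consequence.

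\begin{corollary}\label{obstruction}
Let $Y$ be a product of labels on $S$. Let $X$ be a sum of $m$ tensors of the same format as $Y$, each a real restriction of a product of labels on $S$ of weight at most $W$. If $F(X,Y)\ge\frac12$, then
$w(Y)\le W+\Delta(S)\log(2m)$.
\end{corollary}

\subsection{This paper}

Corollary~\ref{obstruction} tolerates errors in a product of labels. Such a product is itself a stabilizer state when its dimensions are powers of two. To bring in a magic state, we write a product of labels as a sum of networks that contain one. The terms of this sum are exponentially larger than their total. A constant error in the magic state is therefore useless, and we need precision $2^{-Cn}$ for a large constant $C$. Averaging reduces the error to $\delta$ at a cost of $\delta^{-2}$ in rank, which is far too much. The next theorem replaces the exponent $2$ by any positive number.

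\begin{theorem}[Precision amplification]\label{amplification}
Suppose that the conclusion of Theorem~\ref{main} fails for $T$. Then for every state $\psi$ and every $\eta\in(0,1]$ there is a constant $K\ge1$ such that
\[
\chi_\delta(\psi^{\otimes n})\le K\,2^{\eta n}\,\delta^{-\eta}\qquad\text{for all $n\ge1$ and $0<\delta\le1$.}
\]
\end{theorem}

\parag{Main results}
\begin{enumerate}
\item We prove Theorem~\ref{amplification}. This part does not use Theorem~\ref{prices}.
\item We exhibit a state on $134$ qubits that violates its conclusion. This proves Theorem~\ref{main} for $T$.
\item We extend the bound from $T$ to every pure state that is not a stabilizer state.
\end{enumerate}

\parag{Paper overview}
In Section~\ref{sec:corr} we introduce correlation rank and prove the bound with exponent $2$. In Section~\ref{sec:weighted} we define the weighted rank functionals and prove Theorem~\ref{amplification}. Section~\ref{sec:price} contains the lower bound for $T$, and Section~\ref{sec:all} treats arbitrary states.

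\section{Correlation rank}\label{sec:corr}

In this section we express Theorem~\ref{main} in terms of one asymptotic parameter. We then bound approximate rank by this parameter for a dense set of states.

\parag{Notation}
A \emph{stabilizer map} is a composition of Clifford unitaries, of maps that append a qubit in state $\ket0$, and of maps that apply $\bra0$ or $\bra1$ to a qubit. It sends each stabilizer state to a multiple of a stabilizer state, so it does not increase $\chi$. A \emph{stabilizer instrument} is a finite family $(K_y)$ of stabilizer maps with a common domain and with $\sum_yK_y^\dagger K_y=I$. We use that $\chi$ is sub-additive under sums, sub-multiplicative under $\otimes$ and invariant under permutations of qubits, and that $\chi\le2^q$ on $q$ qubits.

\subsection{Definition}

\begin{definition}
The \emph{correlation rank} of a nonzero vector $\psi$ is
\[
\kappa(\psi)=\min\Bigl\{\frac{\chi(\varphi)}{F(\varphi,\psi)} : \langle\varphi,\psi\rangle\ne0\Bigr\}.
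\]
Its regularisation is $\akappa(\psi)=\lim_{n\to\infty}\kappa(\psi^{\otimes n})^{1/n}$. We call $\psi$ \emph{compressible} if $\akappa(\psi)=1$.
\end{definition}

The minimum exists because stabilizer states span only finitely many subspaces. We have $\kappa\ge1$ and $\kappa(\psi\otimes\psi')\le\kappa(\psi)\kappa(\psi')$. By Fekete's lemma the limit exists and equals the infimum over $n$. So the conclusion of Theorem~\ref{main} holds for $\psi$ exactly when $\psi$ is not compressible, and one may then take $c=\log\akappa(\psi)$.

\subsection{Error reduction by averaging}

The first lemma is a sampling argument in the spirit of \cite{BG16,BBC19}.

\begin{lemma}\label{sampling}
For $n\ge1$ and $0<\delta\le1$ we have $\chi_\delta(T^{\otimes n})\le2\kappa(T^{\otimes n})\,\delta^{-2}$.
\end{lemma}

\begin{proof}
The reflection $R=2TT^\dagger-I=e^{-i\pi/4}\ket0\bra1+e^{i\pi/4}\ket1\bra0$ is a Clifford unitary. For $J\subseteq\{1,\dots,n\}$, let $R_J$ apply $R$ to the qubits in $J$. The average of $R_J$ over all $J$ is $((I+R)/2)^{\otimes n}$, the orthogonal projection onto $T^{\otimes n}$.

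Let $\varphi$ attain $\kappa(T^{\otimes n})$, and put $f=F(\varphi,T^{\otimes n})$. Scale $\varphi$ so that its projection equals $T^{\otimes n}$. Then $\norm\varphi^2=1/f$. Let $u$ be the mean of $t=\lceil1/(f\delta^2)\rceil$ independent samples $R_J\varphi$ with $J$ uniform. Each sample has expectation $T^{\otimes n}$ and squared norm $1/f$, so
\[
\EE\,\norm{u-T^{\otimes n}}^2\le\frac1{tf}\le\delta^2 .
\]
Some choice of $u$ thus has error at most $\delta$, and $\chi(u)\le t\chi(\varphi)\le2\chi(\varphi)/(f\delta^2)$.
\end{proof}

A \emph{circuit state} is a state prepared from $\ket{0^q}$, up to a phase, by Clifford gates and gates $\mathrm{diag}(1,e^{i\pi/4})$. For each $q$, the circuit states are dense among all states \cite[Section 4.5]{NC00}. The passage from $T$ to circuit states is known, see \cite{BG16,MT24}. We include the proof.

\begin{lemma}\label{gadget}
Let $\psi$ be a circuit state prepared with $\tau\ge1$ gates $\mathrm{diag}(1,e^{i\pi/4})$. For $n\ge1$ and $0<\delta\le1$,
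\[
\chi_\delta(\psi^{\otimes n})\le2\kappa(T^{\otimes\tau n})\,\delta^{-2}.
\]
\end{lemma}

\begin{proof}
One can apply $\mathrm{diag}(1,e^{i\pi/4})$ to a qubit as follows. Apply a CNOT from the qubit to a copy of $T$, measure that copy, and apply $\mathrm{diag}(1,i)$ to the qubit if the outcome is $1$. Both outcomes have probability $\frac12$, and both give the desired result up to a phase.

Do this for all $m=\tau n$ such gates in the circuit for $\psi^{\otimes n}$. We obtain a stabilizer instrument $(K_y)_{y\in\{0,1\}^m}$ on $m$ qubits such that $2^{m/2}K_yT^{\otimes m}$ equals $\psi^{\otimes n}$ up to a phase, for every $y$. Write $T^{\otimes m}=u+e$ with $\norm e\le\delta$ and $\chi(u)=\chi_\delta(T^{\otimes m})$. Since $\sum_y\norm{K_ye}^2=\norm e^2$, some $y$ has $\norm{2^{m/2}K_ye}\le\delta$. For this $y$, a multiple of $K_yu$ is within $\delta$ of $\psi^{\otimes n}$. Hence $\chi_\delta(\psi^{\otimes n})\le\chi_\delta(T^{\otimes m})$, and Lemma~\ref{sampling} applies.
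\end{proof}

\section{Weighted rank functionals}\label{sec:weighted}

The goal of this section is Theorem~\ref{amplification}. We introduce a functional that charges a vector both for its rank and for a small power of its norm. We then consider the largest value per qubit that its regularisation takes on any state. The error in an approximation is again a vector on qubits, so it obeys the same worst-case bound, with a discount for its small norm. This will force the worst case to be trivial.

Monotones that are homogeneous of a fractional degree in the norm also occur in the work of Jensen and Vrana on LOCC transformations \cite{JV20}.

\subsection{Definition and key properties}

Fix $\lambda\in(0,\frac12]$.

\begin{definition}
For a vector $v$ on $q$ qubits, define
\[
N_\lambda(v)=\inf\Bigl\{\sum_i\chi(v_i)\,\norm{v_i}^\lambda : v=\sum_iv_i\Bigr\},
\qquad
\aN_\lambda(v)=\lim_{n\to\infty}N_\lambda(v^{\otimes n})^{1/n}.
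\]
The infimum is over finite decompositions into arbitrary vectors on $q$ qubits.
\end{definition}

Concatenating decompositions gives $N_\lambda(u+v)\le N_\lambda(u)+N_\lambda(v)$. Multiplying them gives $N_\lambda(u\otimes v)\le N_\lambda(u)N_\lambda(v)$. In particular, the limit exists and is at most $N_\lambda(v)$. The functional $N_\lambda$ is also invariant under permutations of qubits.

\begin{proposition}\label{props}
Let $u,v$ be vectors on $q$ qubits.
\begin{enumerate}
\item $\aN_\lambda(av)=|a|^\lambda\aN_\lambda(v)$ for $a\in\CC$, and $\aN_\lambda(v^{\otimes m})=\aN_\lambda(v)^m$.
\item $\norm v^\lambda\le\aN_\lambda(v)\le\chi(v)\norm v^\lambda\le2^q\norm v^\lambda$.
\item $\aN_\lambda(u+v)\le\aN_\lambda(u)+\aN_\lambda(v)$.
\item $|\aN_\lambda(u)-\aN_\lambda(v)|\le2^q\norm{u-v}^\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement 1 follows from the definition. For the upper bound in statement 2, use the decomposition with one term. For the lower bound, note that $\norm{\sum_iv_i}^\lambda\le\sum_i\norm{v_i}^\lambda$ and that $\chi\ge1$ on nonzero vectors, and apply this to $v^{\otimes n}$.

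For statement 3 we expand a tensor power binomially, as is usual for spectral functionals \cite{Str88,CVZ23}. Let $\eps>0$. There is a constant $L\ge1$ such that $N_\lambda(x^{\otimes j})\le L(\aN_\lambda(x)+\eps)^j$ for $x\in\{u,v\}$ and all $j\ge0$. Each of the $2^n$ terms of $(u+v)^{\otimes n}$ is a permutation of some $u^{\otimes j}\otimes v^{\otimes(n-j)}$. Therefore
\[
N_\lambda((u+v)^{\otimes n})\le\sum_{j=0}^n\binom njN_\lambda(u^{\otimes j})N_\lambda(v^{\otimes(n-j)})
\le L^2\bigl(\aN_\lambda(u)+\aN_\lambda(v)+2\eps\bigr)^n .
\]
Take $n$th roots, let $n\to\infty$, and then let $\eps\to0$. Statement 4 follows from statements 2 and 3.
\end{proof}

\subsection{The worst case}

\begin{proposition}\label{collapse}
If $T$ is compressible, then $\aN_\lambda(\psi)=1$ for every state $\psi$.
\end{proposition}

\begin{proof}
Define
\[
\mu=\sup\Bigl\{\tfrac1q\log\aN_\lambda(\psi) : q\ge1,\ \psi\text{ a state on $q$ qubits}\Bigr\}.
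\]
By Proposition~\ref{props} we have $0\le\mu\le1$, and it suffices to show $\mu=0$. By homogeneity, every vector $e$ on any number $q'$ of qubits satisfies
\begin{equation}\label{worst}
\aN_\lambda(e)\le2^{\mu q'}\norm e^\lambda .
\end{equation}

Fix $s>0$. Let $\psi$ be a circuit state on $q$ qubits, prepared with $\tau$ gates $\mathrm{diag}(1,e^{i\pi/4})$. We may assume $\tau\ge1$, since eight such gates compose to the identity. Lemma~\ref{gadget} with $\delta=2^{-sqn}$ gives $\psi^{\otimes n}=u+e$, where
\[
\chi(u)\le2\kappa(T^{\otimes\tau n})\,2^{2sqn},\qquad\norm e\le2^{-sqn},\qquad\norm u\le2 .
\]
We bound $\aN_\lambda(u)$ by its rank and $\aN_\lambda(e)$ by \eqref{worst} with $q'=qn$. Sub-additivity then gives
\[
\aN_\lambda(\psi)^n=\aN_\lambda(\psi^{\otimes n})\le4\kappa(T^{\otimes\tau n})\,2^{2sqn}+2^{(\mu-\lambda s)qn}.
\]
Since $T$ is compressible, $\kappa(T^{\otimes\tau n})^{1/n}\to1$. Taking $n$th roots and letting $n\to\infty$ yields
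\begin{equation}\label{step}
\tfrac1q\log\aN_\lambda(\psi)\le\max\{2s,\ \mu-\lambda s\}.
\end{equation}
The right-hand side depends neither on $\tau$ nor on $q$. Circuit states are dense and $\aN_\lambda$ is continuous on $q$ qubits, so \eqref{step} holds for every state. Taking the supremum gives $\mu\le\max\{2s,\mu-\lambda s\}$. As $\mu$ is finite and $\lambda s>0$, this means $\mu\le2s$. Finally let $s\to0$.
\end{proof}

\begin{proof}[\bfseries\upshape Proof of Theorem~\ref{amplification}]
The hypothesis says that $T$ is compressible. Put $\lambda=\eta/2$. By Proposition~\ref{collapse} there is a constant $K_0\ge1$ such that, for every $n$, we can write $\psi^{\otimes n}=\sum_iv_i$ with
\[
\sum_i\chi(v_i)\norm{v_i}^\lambda\le L:=K_0\,2^{\eta n/2}.
\]
Let $\theta=(\delta/L)^2\le1$, and let $u$ be the sum of those $v_i$ with $\norm{v_i}>\theta$. The omitted terms satisfy
\[
\norm{\psi^{\otimes n}-u}\le\theta^{1-\lambda}\sum_i\norm{v_i}^\lambda\le\theta^{1/2}L=\delta .
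\]
The retained terms satisfy
\[
\chi(u)\le\theta^{-\lambda}L=L^{1+\eta}\delta^{-\eta}\le K_0^2\,2^{\eta n}\delta^{-\eta}.\qedhere
\]
\end{proof}

\section{The lower bound for the $T$ state}\label{sec:price}

In this section we show that $T$ is not compressible. We first bound the weight of a stabilizer state shared by three sites. Next we write two crossing labels as a sum of two networks of three-site tensors. Finally we replace those tensors by very precise stabilizer approximations, and find that the crossing labels become too cheap.

\subsection{Stabilizer states on three sites}

We use the normal form of Bravyi, Fattal and Gottesman \cite{BFG06}. It states that a stabilizer state whose qubits are divided among three parties is equivalent, under a Clifford unitary at each party, to a tensor product of GHZ states $(\ket{000}+\ket{111})/\sqrt2$ shared by all three, Bell pairs $(\ket{00}+\ket{11})/\sqrt2$ shared by two, and local qubits $\ket0$.

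\begin{lemma}\label{stabweight}
Let $P_1,P_2,P_3$ be distinct sites. For $\{i,j,k\}=\{1,2,3\}$ put
$\theta_i=\frac12(|P_iP_j|+|P_iP_k|-|P_jP_k|)$.
A stabilizer state with $q_i$ qubits at $P_i$ is a complex restriction of a product of labels of weight at most $\theta_1q_1+\theta_2q_2+\theta_3q_3$.
\end{lemma}

\begin{proof}
Up to scalars, Bell pairs and GHZ states are labels of dimension two. We have $\Delta(\{P_i,P_j\})=\theta_i+\theta_j$ and $\Delta(\{P_1,P_2,P_3\})=\theta_1+\theta_2+\theta_3$. So each label in the normal form has weight equal to the sum of the numbers $\theta_i$ over the qubits it occupies. Distinct labels occupy distinct qubits, and each $\theta_i$ is nonnegative.
\end{proof}

\subsection{Two crossing labels}

Let $S$ consist of the five sites
\[
A=(1,0),\quad B=(-1,0),\quad C=(0,1),\quad D=(0,-1),\quad O=(0,0).
\]
Then $\Delta(S)=2\sqrt2$. Define
\[
Y=D_{\{A,B\}}(2^6)\otimes D_{\{C,D\}}(2^{64}),\qquad w(Y)=2\cdot6+2\cdot64=140,\qquad\norm Y=2^{35}.
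\]
Decompositions of crossing labels into two terms are studied in \cite{OAI26a}; see \cite[Section 14]{Fen26}. We need only the classical one that comes from anticommuting matrices.

Let $\sigma_x,\sigma_z$ be the Pauli matrices. For $1\le a\le64$ put
\[
\gamma_a=\sigma_z^{\otimes(a-1)}\otimes\sigma_x\otimes I^{\otimes(64-a)}.
\]
These are real symmetric signed permutation matrices of size $2^{64}$, and $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}I$. Encoding $a$ in six qubits, define a state on $6+64+64=134$ qubits by
\[
\Gamma=2^{-35}\sum_{a,c,k}(\gamma_a)_{ck}\,\ket a\ket c\ket k .
\]
For $P\in\{A,B\}$ and $Q\in\{C,D\}$, let $\Gamma_{PQ}$ be this state with $a$ placed at $P$, with $c$ at $Q$ and with $k$ at $O$. Let $\Phi=\sum_k\bra k\bra k$ contract two registers of $64$ qubits at $O$. It has norm $2^{32}$.

\begin{lemma}\label{identity}
$Y=2^{69}\bigl(\Phi(\Gamma_{AC}\otimes\Gamma_{BD})+\Phi(\Gamma_{BC}\otimes\Gamma_{AD})\bigr)$.
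\end{lemma}

\begin{proof}
Consider the entry with indices $a,b,c,d$ at $A,B,C,D$. The first contraction gives
$2^{-70}\sum_k(\gamma_a)_{ck}(\gamma_b)_{dk}=2^{-70}(\gamma_a\gamma_b)_{cd}$.
The second gives $2^{-70}(\gamma_b\gamma_a)_{cd}$. Their sum is $2^{-69}\delta_{ab}\delta_{cd}$.
\end{proof}

Each of the four triangles $PQO$ has $|PO|=|QO|=1$ and $|PQ|=\sqrt2$. In Lemma~\ref{stabweight} this gives $\theta_P=\theta_Q=1/\sqrt2$ and $\theta_O=1-1/\sqrt2$. A stabilizer state in the format of $\Gamma_{PQ}^{\otimes j}$ is therefore a complex restriction of a product of labels of weight at most
\begin{equation}\label{hubweight}
\bigl(6\theta_P+64\theta_Q+64\theta_O\bigr)j=(64+3\sqrt2)\,j .
\end{equation}

\subsection{Comparing the weights}

\begin{theorem}\label{Tcase}
The state $T$ is not compressible.
\end{theorem}

\begin{proof}
Suppose that it is. Apply Theorem~\ref{amplification} to $\Gamma$ with $\eta=10^{-4}$, and let $K$ be the resulting constant. Let $n\ge2$ and $\delta=2^{-70n}$. For $1\le j\le n$ choose a vector $u_j$ with
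\[
\norm{u_j-\Gamma^{\otimes j}}\le\delta,\qquad\chi(u_j)\le K\,2^{71\eta n}.
\]
Let $u_0$ be the scalar $1$.

Take the $n$th tensor power of the identity in Lemma~\ref{identity}. Index the terms by the set $J\subseteq\{1,\dots,n\}$ of positions at which the first summand is chosen, and write $j=|J|$. This gives
\begin{equation}\label{expansion}
Y^{\otimes n}=2^{69n}\sum_J L_J\Bigl(\Gamma_{AC}^{\otimes j}\otimes\Gamma_{BD}^{\otimes j}\otimes\Gamma_{BC}^{\otimes(n-j)}\otimes\Gamma_{AD}^{\otimes(n-j)}\Bigr).
\end{equation}
The map $L_J$ reorders registers within each site and applies $n$ copies of $\Phi$ at $O$. It is thus a tensor product of local maps, and its operator norm is $2^{32n}$.

In each term of \eqref{expansion}, replace the four tensor powers by $u_j,u_j,u_{n-j},u_{n-j}$, placed on the same sites. Call the resulting tensor $X'$. Each fourfold product changes by at most $(1+\delta)^4-1\le15\delta$ in norm. Hence
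\[
\norm{X'-Y^{\otimes n}}\le2^{69n}\cdot2^n\cdot2^{32n}\cdot15\delta=15\cdot2^{-3n}\,\norm{Y^{\otimes n}}\le\tfrac12\norm{Y^{\otimes n}}.
\]
Let $X$ be the entrywise real part of $X'$. Since $Y$ is real, $X$ obeys the same error bound. By \eqref{distfid} we get $F(X,Y^{\otimes n})\ge\frac34$.

Now expand each of the four vectors into stabilizer states. This writes $X'$ as a sum of at most $2^nK^42^{284\eta n}$ terms. By \eqref{hubweight}, each term is a complex restriction of a product of labels $Z$ on $S$ of weight at most
\[
W=(64+3\sqrt2)\bigl(j+j+(n-j)+(n-j)\bigr)=(128+6\sqrt2)\,n .
\]
The coefficient of the term is absorbed into one of the five local maps, so its size plays no role. Split each local map into its real and imaginary parts. As $Z$ is real, the real part of the term is a sum of $16$ real restrictions of $Z$. So $X$ is a sum of
\[
m\le16K^4\,2^{(1+284\eta)n}
\]
real restrictions of products of labels of weight at most $W$.

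Corollary~\ref{obstruction}, applied to $Y^{\otimes n}$ and $X$, now gives
\[
140n\le(128+6\sqrt2)\,n+2\sqrt2\,\bigl((1+284\eta)n+\log(32K^4)\bigr).
\]
Divide by $n$ and let $n\to\infty$. We obtain $12-8\sqrt2\le568\sqrt2\,\eta$. The left-hand side exceeds $0.68$ and the right-hand side is less than $0.09$. This is a contradiction.
\end{proof}

\begin{remark}
The proof needs much less than statement (d) of Theorem~\ref{prices}. Taking $\delta=2^{-Cn}$ for a larger constant $C$, and decreasing $\eta$ accordingly, makes the relative error of $X$ decay at any prescribed exponential rate. It would be enough to have Corollary~\ref{obstruction} for one such rate.
\end{remark}

\section{Arbitrary non-stabilizer states}\label{sec:all}

It remains to show that $T$ is compressible as soon as any non-stabilizer state is. The argument parallels Reichardt's theorem that every pure non-stabilizer state is a universal resource \cite{Rei05}. We first prove two closure properties of compressible vectors, and then use them to reach $T$.

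\subsection{Closure properties}

Compressibility is preserved by nonzero scalars, Clifford unitaries and tensor products. If $\psi$ is a compressible state, then there are unit vectors $\varphi_n$ with
\begin{equation}\label{witness}
\chi(\varphi_n)\le2^{o(n)},\qquad a_n:=|\langle\varphi_n,\psi^{\otimes n}\rangle|\ge2^{-o(n)}.
\end{equation}

\begin{lemma}\label{postselect}
Let $\psi$ be a compressible state on $q$ qubits. If $\psi'=(I\otimes\bra{0^{q-1}})\psi$ is nonzero, then $\psi'$ is compressible.
\end{lemma}

\begin{proof}
On each of $n$ copies, measure the last $q-1$ qubits. Call the copy a success if the outcome is $0^{q-1}$, and otherwise measure its first qubit as well. This is a stabilizer instrument $(K_y)$. If the outcome $y$ has $k$ successes, then $K_y\psi^{\otimes n}$ is a multiple of $\psi'^{\otimes k}$.

Let $p=\norm{\psi'}^2$, and let $G$ be the set of outcomes with at least $pn/2$ successes. By the Chernoff bound, $\sum_{y\notin G}\norm{K_y\psi^{\otimes n}}^2$ decays exponentially. For large $n$ it is therefore at most $a_n^2/4$. We have
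\[
a_n\le\sum_y|\langle K_y\varphi_n,K_y\psi^{\otimes n}\rangle|,
\]
and by Cauchy--Schwarz the outcomes outside $G$ contribute at most $a_n/2$. Cauchy--Schwarz also gives $\sum_y\norm{K_y\varphi_n}\,\norm{K_y\psi^{\otimes n}}\le1$. So some $y\in G$ satisfies $F(K_y\varphi_n,K_y\psi^{\otimes n})\ge a_n^2/4$. If this outcome has $k$ successes, then
\[
\akappa(\psi')^{pn/2}\le\kappa(\psi'^{\otimes k})\le4\chi(\varphi_n)/a_n^2\le2^{o(n)}.
\]
Hence $\akappa(\psi')=1$.
\end{proof}

\begin{lemma}\label{closed}
A limit of compressible single-qubit states is compressible.
\end{lemma}

\begin{proof}
Let $\zeta$ be such a limit, and let $\zeta^\perp$ be a state orthogonal to it. Take a compressible state $\psi=\alpha\zeta+\beta\zeta^\perp$ with $\xi=|\beta|^2\le\frac14$. We may assume $\xi>0$. Let $\varphi_n$ be as in \eqref{witness}.

Expand $\psi^{\otimes n}$ in the orthonormal basis $(\zeta_J)_J$, where $\zeta_J$ has $\zeta^\perp$ at the positions in $J$ and $\zeta$ elsewhere. The part with $|J|>2\xi n$ has exponentially small norm, which is at most $a_n/2$ for large $n$. There are at most $2^{h(2\xi)n}$ remaining sets $J$, where $h$ is the binary entropy function. By Cauchy--Schwarz, one of them satisfies
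\[
F(\varphi_n,\zeta_J)\ge\tfrac14a_n^2\,2^{-h(2\xi)n}.
\]
Apply a unitary that sends $\zeta^\perp$ to $\zeta$ at each position in $J$. A single-qubit unitary is a linear combination of four Pauli matrices, so this multiplies the stabilizer rank by at most $4^{|J|}\le2^{4\xi n}$. We conclude that $\log\akappa(\zeta)\le h(2\xi)+4\xi$. Now let $\xi\to0$.
\end{proof}

\subsection{Reaching the $T$ state}

\begin{proposition}\label{reduction}
If some non-stabilizer state $\psi$ is compressible, then so is $T$.
\end{proposition}

\begin{proof}
We first produce a compressible vector $\ket0+z\ket1$ with $0<|z|<1$. After a Clifford unitary we may assume that, among all stabilizer states, $\ket{0^q}$ has the largest overlap with $\psi=\sum_x\psi_x\ket x$. Then $\psi_0\ne0$. Since $\psi$ is not a stabilizer state, $\psi_x\ne0$ for some $x\ne0$. After a circuit of CNOT gates we may assume $x=10\cdots0$.

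Put $z=\psi_x/\psi_0$. By maximality, $0<|z|\le1$. Choose $k$ so that $i^{-k}z$ has positive real part. If $|z|=1$, then the stabilizer state $(\ket{0^q}+i^k\ket x)/\sqrt2$ has overlap $|\psi_0|\,|1+i^{-k}z|/\sqrt2>|\psi_0|$ with $\psi$, which is impossible. Thus $|z|<1$, and $\ket0+z\ket1$ is compressible by Lemma~\ref{postselect}.

Suppose that $\ket0+z_1\ket1$ and $\ket0+z_2\ket1$ are compressible. Applying a CNOT to their tensor product, and then $\bra0$ to the target, gives $\ket0+z_1z_2\ket1$. This vector is compressible by Lemma~\ref{postselect}. Using also the Clifford gate $\mathrm{diag}(1,i)$, we find that $\ket0+z^m\ket1$ and $\ket0+iz^m\ket1$ are compressible for all $m\ge1$.

For $t\in\CC$ put $v(t)=\cosh t\,\ket0+\sinh t\,\ket1$, which is never zero. Let
\[
\Lambda=\{t\in\CC : v(t)\text{ is compressible}\}.
\]
We have $v(-t)=\sigma_zv(t)$. Applying a CNOT to $v(t)\otimes v(t')$, and then $\bra0+\bra1$ to the control, gives $v(t+t')$. Up to a scalar and a swap, this is a Clifford unitary followed by the map in Lemma~\ref{postselect}. So $\Lambda$ is an additive subgroup of $\CC$, and it is closed by Lemma~\ref{closed}.

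The group $\Lambda$ contains $\artanh(z^m)$ and $\artanh(iz^m)$. As $m\to\infty$, these nonzero numbers tend to $0$ and the ratio of the second to the first tends to $i$. They therefore generate lattices of arbitrarily fine mesh, and $\Lambda=\CC$. Finally, $T$ is a multiple of $v(t)$ for any $t$ with $\tanh t=e^{i\pi/4}$.
\end{proof}

\begin{proof}[\bfseries\upshape Proof of Theorem~\ref{main}]
By Theorem~\ref{Tcase} and Proposition~\ref{reduction}, a non-stabilizer state $\psi$ has $c=\log\akappa(\psi)>0$. For every $n$ and every $\varphi$ not orthogonal to $\psi^{\otimes n}$ we then have
\[
\frac{\chi(\varphi)}{F(\varphi,\psi^{\otimes n})}\ge\kappa(\psi^{\otimes n})\ge2^{cn}.
\]
For orthogonal $\varphi$ there is nothing to prove.
\end{proof}

\begin{remark}
A single stabilizer state has fidelity $\cos^2(\pi/8)$ with $T$. The best constant for $T$ in Theorem~\ref{main} thus satisfies
\[
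0<\log\akappa(T)\le-2\log\cos(\pi/8)<0.229 .
\]
Proposition~\ref{collapse} takes a supremum over states on arbitrarily many qubits, which is why we obtain no numerical lower bound. Finding one remains open.
\end{remark}

\end{document}
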